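\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Eig}{\operatorname{Eig}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[M\"obius disjointness]{Asymptotic orthogonality of powers and M\"obius disjointness for all continuous quasi-periodic cocycles}
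\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Sarnak's M\"obius disjointness conjecture, with ordinary averages, for the projective action of every continuous $GL(m,\R)$-cocycle over a torus translation. This removes the assumptions of analyticity, almost reducibility, one frequency and $m=2$ from a theorem of Huang, Wang, Wang and Zhou. The conjecture is also proved for all quasi-periodically forced circle homeomorphisms, in particular for all continuous skew products on $\T^2$. The proof rests on the fact that large prime powers of a totally ergodic finite tower of compact Lie group extensions are asymptotically orthogonal.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/\Z$. A frequency $\alpha\in\T^d$ and a map $A\in C^0(\T^d,GL(m,\R))$ determine a quasi-periodic cocycle $(\alpha,A)$. Its projective action is the homeomorphism
\[
T_{(\alpha,A)}:\T^d\times\RP^{m-1}\to\T^d\times\RP^{m-1},\qquad (x,[v])\mapsto(x+\alpha,[A(x)v]).
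\]
We study the correlation of its orbits with the M\"obius function $\mu$, which equals $(-1)^k$ on products of $k$ distinct primes and vanishes on the other positive integers. By a topological dynamical system (t.d.s.) we mean a homeomorphism of a compact metric space.

\begin{Conjecture}[Sarnak \cite{S}]
If a t.d.s.\ $(Z,T)$ has zero topological entropy, then
\begin{equation}\label{sarnak}
\lim_{N\to\infty}\frac1N\sum_{n\le N}\mu(n)f(T^nz)=0\qquad\text{for all }f\in C(Z),\ z\in Z.
\end{equation}
\end{Conjecture}

Cocycles of rotations give the skew products $(x,y)\mapsto(x+\alpha,y+h(x))$ on $\T^2$. After work of Liu--Sarnak \cite{LS} and Ku\l aga-Przymus--Lema\'nczyk \cite{KL}, the conjecture was proved for analytic $h$ by Wang \cite{W}. The regularity was lowered in \cite{HWY,KLR}, and then to $C^{1+\eps}$ by de Faveri \cite{dF}. Chang, Wang and Zhou \cite{CWZ} treat H\"older $h$ of degree zero under arithmetic and deviation conditions, and record that the H\"older case of nonzero degree is open. For continuous $h$ the logarithmically averaged version of \eqref{sarnak} is due to Huang, Tan and Xu \cite{HTX}, following Frantzikinakis and Host \cite{FH}. The two-point Chowla conjecture, proved in the recent preprint \cite{O}, accounts for systems whose invariant measures all have singular spectrum. Skew products can have a Lebesgue component, and we do not use \cite{O}.

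In the non-commutative case, Huang, Wang, Wang and Zhou \cite{HWWZ} proved \eqref{sarnak} for one-frequency analytic $SL(2,\R)$-cocycles that are almost reducible, and observed that a positive Lyapunov exponent also suffices. This leaves out the critical cocycles, as well as cocycles with zero exponent that are less regular or have more frequencies. We show that no hypothesis is needed.

\begin{Theorem}\label{main}
For all $d,m\ge1$, $\alpha\in\T^d$ and $A\in C^0(\T^d,GL(m,\R))$, the system $T_{(\alpha,A)}$ satisfies \eqref{sarnak}.
\end{Theorem}

For Schr\"odinger cocycles $S_{v,E}=\left(\begin{smallmatrix}E-v&-1\\1&0\end{smallmatrix}\right)$, the results of \cite{HWWZ} cover typical analytic potentials and the almost Mathieu potential $2\lambda\cos2\pi x$ with $\lambda\ne\pm1$. The following special case of Theorem \ref{main} includes the critical coupling.

\begin{Corollary}
The system $T_{(\alpha,S_{v,E})}$ satisfies \eqref{sarnak} for every $\alpha\in\T^d$, $v\in C^0(\T^d,\R)$ and $E\in\R$.
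\end{Corollary}

The fibre maps do not have to be projective.

\begin{Theorem}\label{circle}
Let $\alpha\in\T^d$. Then \eqref{sarnak} holds for every homeomorphism $(x,y)\mapsto(x+\alpha,g_x(y))$ of $\T^d\times\T$. It also holds for $(x,k)\mapsto(x+\alpha,\phi(x)k)$ whenever $K$ is a compact metrizable group and $\phi\in C^0(\T^d,K)$.
\end{Theorem}

Nor does the base have to be a translation. Call an ergodic measure preserving system a \emph{Lie tower} if it is obtained from a point by finitely many measurable extensions by compact Lie groups, finite groups being allowed. We obtain the short interval estimate
\begin{equation}\label{short}
\lim_{M\to\infty}\limsup_{N\to\infty}\frac1N\sum_{n\le N}\ \sup_{z\in Z}\Big|\frac1M\sum_{h\le M}\mu(n+h)f(T^hz)\Big|=0\qquad\text{for all }f\in C(Z),
\end{equation}
which is a form of the strong MOMO property of \cite{AKLR} and implies \eqref{sarnak} uniformly in $z$.

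\begin{Theorem}\label{general}
Let $(Y,T)$ be a t.d.s.\ with at most countably many ergodic measures, each of which gives a factor of a Lie tower. Then \eqref{short} holds for $(Y,T)$ and for each of the following extensions of it:
\begin{enumerate}
\item[(a)] the projective action of a cocycle $A\in C^0(Y,GL(m,\R))$;
\item[(b)] a homeomorphism $(y,\theta)\mapsto(Ty,g_y(\theta))$ of $Y\times\T$;
\item[(c)] a continuous extension by a compact metrizable group.
\end{enumerate}
\end{Theorem}

For instance, $Y$ can be a minimal nilsystem, such as the skew-shift. It can also be any uniquely ergodic map of $\T^d$ of the form
\[
(x_1,\dots,x_d)\mapsto\big(x_1+\alpha,\ x_2+h_1(x_1),\ \dots,\ x_d+h_{d-1}(x_1,\dots,x_{d-1})\big)
\]
with continuous $h_i$. All these results come from one statement in ergodic theory. An eigenfunction is called \emph{rational} if its eigenvalue is a root of unity.

\begin{Theorem}\label{aop}
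Let $(X,T)$ and $(X',T')$ be Lie towers, and let $f\in L^2(X)$ be orthogonal to the rational eigenfunctions. Then
\[
\sup_\rho\|\E_\rho(f\mid X')\|_2\longrightarrow0
\]
as the distinct primes $p,q$ tend to infinity, the supremum being over all joinings $\rho$ of $(X,T^p)$ and $(X',T'^{\,q})$.
\end{Theorem}

Thus every totally ergodic Lie tower has asymptotically orthogonal powers. This notion was introduced by El Abdalaoui, Lema\'nczyk and de la Rue \cite{ALR}, who established it for quasi-discrete spectrum. Flaminio, Fr\k aczek, Ku\l aga-Przymus and Lema\'nczyk \cite{FFKL} established it for ergodic affine unipotent maps of connected nilmanifolds. In Theorem \ref{aop} the cocycles are arbitrary measurable maps.

We do not prove the conjecture for all distal systems. Theorem \ref{aop} does not cover general cocycles over odometers or solenoids. Moreover, the countability assumption in Theorem \ref{general} cannot be dropped, even for $Y=\T^2$, without settling the local Fourier uniformity conjecture, which is open (see \cite{P}). Write $e(t)=e^{2\pi it}$.

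\begin{Proposition}\label{barrier}
Fix an irrational $\alpha$. Suppose that \eqref{sarnak} holds for the map $(x,y,z)\mapsto(x+\alpha,y+g(x),z+y)$ of $\T^3$, for every $g\in C^0(\T,\R)$. Then
\begin{equation}\label{fourier}
\lim_{M\to\infty}\limsup_{N\to\infty}\frac1N\sum_{n\le N}\ \sup_{\theta\in\T}\Big|\frac1M\sum_{h\le M}\mu(n+h)e(h\theta)\Big|=0.
\end{equation}
\end{Proposition}

Let us describe the proof and its main difficulty. We make no use of KAM theory or of rigidity. The passage from Theorem \ref{aop} to M\"obius disjointness follows the method of K\'atai \cite{K} and Bourgain--Sarnak--Ziegler \cite{BSZ}, as in \cite{ALR}, together with a theorem of Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT} for the rational spectrum. This method compares primes of similar size, so Theorem \ref{aop} has to be uniform in both $p$ and $q$.

In a joining of $T^p$ and $T'^{\,q}$, the second coordinate does not see the $q$-torsion of the Kronecker factor of $X$. Resampling the first coordinate therefore produces self-joinings of $X$ that become independent on the Kronecker factor as $q\to\infty$. A limit of them would be the product measure if it were $T$-invariant. However, these self-joinings are only $T^p$-invariant, and this information is lost as $p\to\infty$. We restore $T$-invariance in two steps. First we show that the joining is relatively independent over a $T$-invariant factor which is finite over $X'$. Then we resample only along a Sylow $q$-subgroup of the resulting finite Galois group. The obstruction to $T$-invariance is then annihilated both by $p$ and by an integer prime to $p$, so it vanishes.

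Section \ref{prelim} contains the background on group extensions. In section \ref{proofs} we state four propositions and deduce the theorems from them. They are proved in sections \ref{sec-common}--\ref{sec-measures}. Section \ref{sec-barrier} contains the proof of Proposition \ref{barrier}.

\section{Notations and preliminaries}\label{prelim}

\subsection{Group extensions}
A \emph{system} is an invertible measure preserving transformation of a standard probability space. Factors are identified with invariant $\sigma$-algebras modulo null sets. Inside a given joining, $Y\vee W$ is the factor generated by $Y$ and $W$. The relatively independent joining over a common factor $B$ is denoted by $Y\times_BW$, and the group of eigenvalues of an ergodic system by $\Eig(X)\subset S^1$. Compact groups are metrizable, and $K^0$ is the identity component of $K$.

A \emph{$K$-extension} of $Y$ is a skew product $(y,k)\mapsto(Ty,\phi(y)k)$ with $\phi:Y\to K$ measurable and with Haar measure on the fibres. The group $K$ acts on it by right translations. We use the following classical facts, due to Mackey, Furstenberg, Veech and Zimmer; see \cite{F77,G,Z76}.

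\begin{enumerate}
\item[(F1)] Let $Y$ be ergodic and $\phi:Y\to K$ measurable. Right translations act transitively on the ergodic invariant measures on $Y\times K$ that project to the measure of $Y$. The stabilizer $H$ of such a measure $\sigma$ is its \emph{Mackey group}. The system $(Y\times K,\sigma)$ is an $H$-extension of $Y$, given by an $H$-valued cocycle cohomologous to $\phi$. The image of $\sigma$ under a homomorphism $K\to K'$ has the image of $H$ as Mackey group.
\item[(F2)] If $U$ is an ergodic $K$-extension of $Y$, then every automorphism of $U$ over $Y$ is a right translation, and every intermediate factor is $U/H$ for a closed subgroup $H$. Conversely, if a compact group $K$ acts continuously by automorphisms on an ergodic system $U$, then $U$ is an extension of the factor $U/K$ by a quotient group of $K$.
\item[(F3)] Let $U\to B$ be an extension of ergodic systems. The invariant $L^\infty(B)$-modules of finite rank in $L^2(U)$ span $L^2(I)$ for a factor $I$, the \emph{maximal isometric extension} of $B$ in $U$. It is the largest intermediate factor of the form $\hat I/H$, where $\hat I$ is an ergodic compact group extension of $B$. For any ergodic extension $W$ of $B$, the invariant functions on $U\times_BW$ are measurable with respect to $I\vee W$. If $B$ is trivial, $L^2(I)$ is spanned by eigenfunctions.
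\end{enumerate}

If $T^p$ is ergodic, then $I$ is the same for $T$ and $T^p$, since one can add up the $p$ translates of a $T^p$-invariant module. An ergodic extension is \emph{finite} if almost every fibre is finite. It is then a factor of an ergodic extension by a finite group, and has finitely many automorphisms over its base.

\subsection{Lie towers}
\begin{Definition}
A \emph{Lie tower over $Y$} is an ergodic system $U$ with a chain of factors $U=U_s\to\dots\to U_0=Y$, where $U_k$ is an extension of $U_{k-1}$ by a compact Lie group $K_k$. Its \emph{dimension} is $\sum_k\dim K_k$. When $Y$ is a point we speak simply of a Lie tower.
\end{Definition}

Let $U$ be a Lie tower over $Y$ and let $Y'$ be an extension of $Y$. By (F1), every ergodic joining $U\vee Y'$ over $Y$ is a Lie tower over $Y'$ whose groups are subgroups of the $K_k$. In particular, \emph{a Lie tower is a Lie tower, of no larger dimension, over each of its factors}. For the same reason the ergodic components of a power of a Lie tower are Lie towers.

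Every compact Lie group has a subnormal series whose quotients are finite groups, circles, or connected simple groups with trivial centre. We call groups of the last kind \emph{simple}; they have no closed normal subgroups other than the two obvious ones. Hence every tower can be refined so that each $K_k$ is finite, a circle, or simple. Such a tower will be called \emph{refined}.

An eigenfunction $\xi$ of an ergodic $K$-extension $U$ of $Y$ satisfies $\xi(uk)=\chi(k)\xi(u)$ for a character $\chi$ of $K$, and it is a function on $Y$ exactly when $\chi=1$. So $\Eig(U)/\Eig(Y)$ embeds in the group of characters of $K$. Consequently \emph{the eigenvalue group of a Lie tower is finitely generated}. Recall also that the eigenvalues of $T^l$ are the $l$-th powers of those of $T$.

\begin{Lemma}\label{subnormal}
Let $V$ be an ergodic extension of $Y$ by a compact group $L$, and let $U$ be a Lie tower over $Y$ of dimension $r$, with groups $K_1,\dots,K_s$. In an ergodic joining over $Y$, let $H\subset L$ be the Mackey group of $V\vee U\to U$. Then there are closed subgroups
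\[
L=H_0\rhd H_1\rhd\dots\rhd H_s=H
\]
such that $H_{i-1}/H_i$ is a quotient of $K_i$. Moreover:
\begin{enumerate}
\item[(a)] if $L$ is a Lie group, then $\dim L\le\dim H+r$;
\item[(b)] $L^0$ normalizes $H$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $H_i$ be the Mackey group of $V\vee U_i\to U_i$. The system $V\vee U_i$ is an ergodic joining over $U_{i-1}$ of an $H_{i-1}$-extension and a $K_i$-extension. Its Mackey group $G\subset H_{i-1}\times K_i$ projects onto both factors, and $H_i=\{h:(h,1)\in G\}$. Goursat's lemma gives the chain, and (a) follows.

For (b), suppose first that $L$ is a Lie group. If $h\in H$, then $\operatorname{Ad}(h)-1$ maps the Lie algebra $\mathfrak h_{i-1}$ into $\mathfrak h_i$, because $h\in H_i\lhd H_{i-1}$. So $\operatorname{Ad}(h)$ is unipotent on $\mathfrak l/\mathfrak h$. It is also orthogonal for an $L$-invariant inner product, and hence is the identity on $\mathfrak h^\perp$. Thus $H$ centralizes $\exp\mathfrak h^\perp$. This set and $H^0$ generate $L^0$, which proves (b). In general, this argument shows that $L^0$ normalizes $HR$ for each closed normal subgroup $R$ such that $L/R$ is a Lie group. The intersection of these groups $HR$ is $H$.
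\end{proof}

\begin{Lemma}\label{structure}
Let $U$ be a Lie tower over $B$, and let $I$ be the maximal isometric extension of $B$ in $U$. There is a largest finite extension $\ov B$ of $B$ in $U$. It is a Lie tower of dimension zero over $B$, and $I$ is an extension of $\ov B$ by a connected compact Lie group.
\end{Lemma}

\begin{proof}
Let $\hat I$ be an ergodic $L$-extension of $B$ having $I$ as an intermediate factor. Take an ergodic joining of $\hat I$ and $U$ over $I$, and let $H$ be the Mackey group of $\hat I\vee U\to U$. Then $\hat I\cap U=\hat I/H$. This factor contains $I$ and is isometric over $B$, so it equals $I$.

Let $(H_i)$ be the chain of Lemma \ref{subnormal}. The group $L^0H_{i-1}/L^0H_i$ is profinite and is a quotient of a compact Lie group, so it is finite. Hence $\ov B=\hat I/L^0H$ is a Lie tower of dimension zero over $B$. Any finite extension of $B$ in $U$ lies in $I$, so it is $\hat I/H'$ for a closed subgroup $H'\supset H$ of finite index. Since $H'\supset L^0$, it lies in $\ov B$. Finally $H\lhd L^0H$ by Lemma \ref{subnormal}(b), so $I$ is an extension of $\ov B$ by the connected group $L^0H/H$. The subgroups $(H_i\cap L^0H)/H$ form a subnormal series with Lie quotients, so this is a Lie group.
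\end{proof}

\subsection{Lifting relative independence}
The next lemma is a version of a standard argument of Furstenberg \cite{F61,F77}.

\begin{Lemma}\label{lift}
Let $Y'$ be an ergodic $K$-extension of $Y$, and let $B$ be a common factor of $Y$ and an ergodic system $W$. Let $I$ be the maximal isometric extension of $B$ in $Y'$. If a joining $\rho$ of $Y'$ and $W$ projects to $Y\times_BW$, then $\E_\rho(f\mid W)=0$ for every $f\in L^2(Y')$ orthogonal to $L^2(I)$.
\end{Lemma}

\begin{proof}
The average of the translates $\rho a$, $a\in K$, is $\rho^*=Y'\times_BW$. If $\vartheta$ is a continuous probability density on $K$, then $\rho_\vartheta=\int\rho a\,\vartheta(a)\,da$ is invariant and has a bounded density with respect to $\rho^*$. By (F3) this density is $I\vee W$-measurable. Since $\E_{\rho^*}(f\mid I\vee W)=\E(f\mid I)=0$, we get $\int f\otimes g\,d\rho_\vartheta=0$ for all $g\in L^2(W)$. Now let $\vartheta$ concentrate at the identity.
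\end{proof}

\begin{Corollary}\label{product}
Let $\eta$ be a self-joining of a Lie tower $X$. If $\int\xi\otimes g\,d\eta=0$ for all nonconstant eigenfunctions $\xi$ and all $g\in L^2(X)$, then $\eta$ is the product measure.
\end{Corollary}

\begin{proof}
Suppose that $X_k$ is independent of the second copy of $X$. Apply Lemma \ref{lift} with $Y'=X_{k+1}$ and $B$ trivial. Together with the hypothesis, it shows that $X_{k+1}$ is independent of the second copy.
\end{proof}

\subsection{The M\"obius function in short intervals}
The only deep arithmetic input is the following consequence of the exponential sum estimate \cite[Theorem 1.7]{MRT}, applied to $\mu$ at the frequencies $j/l$. For every integer $l\ge1$,
\begin{equation}\label{mrt}
\lim_{M\to\infty}\limsup_{N\to\infty}\frac1N\sum_{n\le N}\Big|\frac1M\sum_{h\le M}\mu(n+lh)\Big|=0.
\end{equation}

\section{Proof of the main theorems}\label{proofs}

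\subsection{Joinings of powers}
The two steps described in the introduction are the following propositions, proved in sections \ref{sec-common} and \ref{sec-sylow}.

\begin{Proposition}\label{common}
Let $(X,T)$ be a totally ergodic refined Lie tower with groups $K_1,\dots,K_s$, and let $p\ge1$. Let $U=X\vee W$ be an ergodic joining of $(X,T^p)$ with a Lie tower $W$, and let $\ov W$ be the largest finite extension of $W$ in $U$. Then $V=X\cap\ov W$ is a $T$-invariant factor of $X$, the system $(V,T)$ is a Lie tower whose groups are quotients of $K_1,\dots,K_s$, and
\[
\E(f\mid\ov W)=\E(f\mid V)\qquad\text{for all }f\in L^2(X).
\]
\end{Proposition}

\begin{Proposition}\label{sylow}
Let $(V,T)$ be a refined Lie tower, and let $p$ be a prime that divides the order of none of its finite groups. Let $v:\hat W\to V$ be a factor map from a Lie tower $\hat W$ of dimension $r$ onto $(V,T^p)$. Let $Q$ be a finite $q$-group of automorphisms of $\hat W$, where $q$ is a prime with $q\ne p$ and $q>r+1$. Then the law of $(v(w\gamma))_{\gamma\in Q}$ is invariant under the diagonal action of $T$ on $V^Q$.
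\end{Proposition}

\subsection{Proof of Theorem \ref{aop}}
We first reduce to totally ergodic towers. Let $l$ be a common multiple of the orders of the torsion subgroups of $\Eig(X)$ and $\Eig(X')$. The finitely many ergodic components of $T^l$ and $T'^{\,l}$ are totally ergodic Lie towers, and $f$ has mean zero on each component of $T^l$. A joining of $T^p$ and $T'^{\,q}$ is a convex combination of joinings of these components under $(T^l)^p$ and $(T'^{\,l})^q$. So we may assume that $X$ and $X'$ are totally ergodic, that $X$ is refined, and that $\int f=0$. By convexity we may also assume that $\rho$ is ergodic. Let $r$ be the dimension of $X'$.

Fix large distinct primes $p,q$ and an ergodic joining $\rho$ of $(X,T^p)$ with the Lie tower $W=(X',T'^{\,q})$. Let $\ov W$ and $V$ be as in Proposition \ref{common}. Choose an ergodic extension $\hat W$ of $W$ by a finite group $\Gamma$ that has $\ov W$ as an intermediate factor. It is a Lie tower of dimension $r$. Let $v:\hat W\to V$ be the factor map and let $Q$ be a Sylow $q$-subgroup of $\Gamma$. Define $\Phi:L^2(X)\to L^2(\hat W)$ by
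\[
\Phi g(w)=\frac1{|Q|}\sum_{\gamma\in Q}\E(g\mid V)\big(v(w\gamma)\big).
\]
Since $Q$ acts trivially on $W$, Proposition \ref{common} gives $\E_\rho(f\mid W)=\E(\Phi f\mid W)$. Hence
\begin{equation}\label{dominate}
\|\E_\rho(f\mid W)\|_2\le\|\Phi f\|_2.
\end{equation}
Average the laws of $(v(w),v(w\gamma))$ over $\gamma\in Q$, and let $\eta$ be the relatively independent extension of this measure from $V\times V$ to $X\times X$. Then
\[
\langle\Phi g_1,\Phi g_2\rangle=\int g_1\otimes\ov{g_2}\,d\eta .
\]
By Propositions \ref{common} and \ref{sylow}, $\eta$ is a self-joining of $(X,T)$ as soon as $p$ and $q$ exceed a bound depending only on $X$ and $X'$.

Let $\xi$ be an eigenfunction of $X$ with eigenvalue $\beta\ne1$. We claim that $\Phi\xi=0$ when $q$ is large in terms of $\beta$. Suppose that $\Phi\xi\ne0$. Then $\xi'=\E(\xi\mid V)\circ v$ is a nonzero eigenfunction of $\hat W$ with eigenvalue $\beta^p$, and the associated character of $\Gamma$ is trivial on $Q$. The order $j$ of this character is therefore prime to $q$. As $\xi'^{\,j}$ is a function on $W$, the number $\beta^{pj}$ is the $q$-th power of an eigenvalue of $T'$. Since $q\nmid pj$, it follows that $\beta$ is a $q$-th power in the finitely generated group $\Eig(X)\cdot\Eig(X')$. But $\beta$ has infinite order, so this happens for only finitely many primes $q$. The claim follows.

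Now take any sequence of triples $(p_n,q_n,\rho_n)$ with $p_n,q_n\to\infty$, and the corresponding $\Phi_n$ and $\eta_n$. The self-joinings of $(X,T)$ form a compact set. By the claim, every limit point of $(\eta_n)$ satisfies the hypothesis of Corollary \ref{product}. So $\eta_n$ converges to the product measure, and $\|\Phi_nf\|_2^2\to|\int f|^2=0$. In view of \eqref{dominate}, the theorem is proved. \qed

\subsection{Proof of Theorem \ref{general}}
We say that an invariant measure $\kappa$ of a t.d.s.\ $(Z,T)$ is \emph{of Lie type} if $(Z,\kappa,T)$ is a factor of $X\times\Omega$, where $X$ is a Lie tower and $\Omega$ is a probability space with the identity map. This is a special case of the enclosed systems of \cite{ADKL}. The next two propositions are proved in sections \ref{sec-katai} and \ref{sec-measures}.

\begin{Proposition}\label{criterion}
If every invariant measure of a t.d.s.\ is a countable convex combination of measures of Lie type, then \eqref{short} holds.
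\end{Proposition}

\begin{Proposition}\label{measures}
Let $(Y,T)$ be a t.d.s., and let $\nu$ be an ergodic measure that gives a factor of a Lie tower. Consider an extension of $Y$ of type \textup{(a)} or \textup{(b)}, or of type \textup{(c)} with a Lie group. Then every invariant measure projecting to $\nu$ is a countable convex combination of measures of Lie type.
\end{Proposition}

In case (c), every continuous function on $Y\times K$ is a uniform limit of functions that factor through Lie quotients of $K$. So we may assume that $K$ is a Lie group; the trivial group gives $Y$ itself. In all three cases an invariant measure of the extension projects to a countable convex combination of ergodic measures of $Y$. These are carried by disjoint invariant sets, so the measure upstairs decomposes accordingly. Propositions \ref{measures} and \ref{criterion} now give \eqref{short}. \qed

\subsection{Proof of Theorems \ref{main} and \ref{circle}}
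Consider an orbit starting over $x\in\T^d$. The closure $Y$ of $x+\Z\alpha$ is a coset of a closed subgroup of $\T^d$. The translation on $Y$ is uniquely ergodic, and is a Lie tower with one step. Apply Theorem \ref{general} to the part of the system lying over $Y$. \qed

\section{The common factor: proof of Proposition \ref{common}}\label{sec-common}

By Lemma \ref{structure}, the factor $\ov W$ exists and is a Lie tower. Every finite extension of $\ov W$ in $U$ is finite over $W$, and so equals $\ov W$. Put $V_k=X_k\cap\ov W$. We show by induction on $k$ that
\begin{enumerate}
\item[(i)] $V_k$ is $T$-invariant, and $\E(f\mid\ov W)=\E(f\mid V_k)$ for all $f\in L^2(X_k)$;
\item[(ii)] for $k\ge1$, $(V_k,T)$ is an extension of $(V_{k-1},T)$ by a quotient of $K_k$.
\end{enumerate}
There is nothing to prove for $k=0$. Assume (i) for $k$, so that $X_k\vee\ov W=X_k\times_{V_k}\ov W$, and write $K=K_{k+1}$.

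\medskip\noindent\textbf{Step 1: Relative independence.}
The system $(X_{k+1},T)$ is a Lie tower over its factor $(V_k,T)$. Apply Lemma \ref{structure} to it, for the transformation $T$. We get $T$-invariant factors
\[
V_k\subset\ov V\subset I\subset X_{k+1},
\]
where $\ov V$ is the largest finite extension of $V_k$, and $I$ is the maximal isometric one. Moreover $I$ is an extension of $\ov V$ by a connected compact Lie group $L$, whose action commutes with $T$. Since $\ov V\vee\ov W$ is finite over $\ov W$, we have $\ov V\subset\ov W$.

Now work in the joining, where the transformation on $X$ is $T^p$. Let $N\subset L$ be the Mackey group of $I\vee\ov W\to\ov W$. As $\ov W$ is a Lie tower over its factor $\ov V$, and $L$ is connected, Lemma \ref{subnormal}(b) shows that $N$ is normal in $L$. By the definition of $N$ we have $I/N\subset\ov W$, and
\begin{equation}\label{IN}
\E(f\mid\ov W)=\E(f\mid I/N)
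\end{equation}
for $f\in L^2(I)$. If $f\in L^2(X_{k+1})$ is orthogonal to $L^2(I)$, then both sides of \eqref{IN} vanish, by Lemma \ref{lift}. Here we use that $I$ is also the maximal isometric extension for $T^p$. So \eqref{IN} holds on all of $L^2(X_{k+1})$, and in particular $V_{k+1}=I/N$. This factor is $T$-invariant because $N$ commutes with $T$. We have proved (i) for $k+1$.

\medskip\noindent\textbf{Step 2: The structure group.}
The group $K$ acts on $X_{k+1}$, commuting with $T$ and trivially on $V_k$. It therefore preserves the factors $\ov V$ and $I$. We claim that it preserves $V_{k+1}$.

If $K$ is connected, it acts trivially on the finite extension $\ov V$. By (F2) it acts on $I$ through elements of $L$, and these preserve $I/N$ because $N$ is normal. If $K$ is finite, then $V_{k+1}\vee X_k\to X_k$ is a finite extension. Since $V_{k+1}\subset\ov W$, the factors $V_{k+1}$ and $X_k$ are relatively independent over $V_k$. So $V_{k+1}\to V_k$ is finite as well, and $V_{k+1}=\ov V$. This proves the claim.

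The $K$-invariant functions on $V_{k+1}$ are those on $V_{k+1}\cap X_k=V_k$. Hence (ii) for $k+1$ follows from (F2). \qed

\section{Resampling along a $q$-group: proof of Proposition \ref{sylow}}\label{sec-sylow}

Let $V=V_s\to\dots\to V_0$ be the tower, and let $v_k:\hat W\to V_k$ be the factor maps. Let $\tilde V_k$ be the space $V_k^Q$ with the law of $(v_k(w\gamma))_{\gamma\in Q}$. With the transformation $T^p$ it is a factor of $\hat W$, hence ergodic. Its measure is also invariant under $Q$, which permutes the coordinates transitively. We regard $V_k$ as the factor of $\tilde V_k$ given by the coordinate $\gamma=1$. We show by induction on $k$ that
\begin{enumerate}
\item[(i)] for $T^p$, the system $\tilde V_k$ is a Lie tower of dimension zero over $V_k$;
\item[(ii)] the measure of $\tilde V_k$ is $T$-invariant.
\end{enumerate}
Both are trivial for $k=0$. Assume them for $k$, and let $K$ be the group of $V_{k+1}\to V_k$. The measure $\sigma$ of $\tilde V_{k+1}$ is a $T^p$-ergodic measure on $\tilde V_k\times K^Q$ lying over that of $\tilde V_k$. Let $G\subset K^Q$ be its Mackey group, that is, its stabilizer. Since $\sigma$ is $Q$-invariant, $G$ is invariant under the permutation action of $Q$ on $K^Q$.

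\medskip\noindent\textbf{Step 1: The group $G$.}
The system $\hat W$ is a Lie tower of dimension at most $r$ over $\tilde V_k$, and it has $\tilde V_{k+1}$ as a factor. So the Mackey group of $\tilde V_{k+1}\vee\hat W\to\hat W$ is trivial, and Lemma \ref{subnormal}(a) gives
\begin{equation}\label{dimG}
\dim G\le r<q-1 .
\end{equation}
The projection $\pr_1(G)$ to the coordinate $\gamma=1$ is the Mackey group of $V_{k+1}\vee\tilde V_k\to\tilde V_k$. By (i) and Lemma \ref{subnormal}(a) it has the same dimension as $K$. Thus if $K$ is connected, $G$ projects onto $K$ in this coordinate, and by symmetry in every coordinate.

Suppose that $K$ is a circle. Then $G^0$ is a nontrivial $Q$-invariant torus. The group $GL(n,\Z)$ has no element of order $q$ when $n<q-1$, so $Q$ acts trivially on $G^0$ by \eqref{dimG}. Hence \emph{$G^0$ is the diagonal circle of $K^Q$}.

Suppose that $K$ is simple. Let $t$ be the number of distinct kernels among the coordinate projections $G\to K$. A closed subgroup of a finite product of simple groups that maps onto each factor, with pairwise distinct kernels, is the whole product; this follows from Goursat's lemma by induction. So $G\cong K^t$, and $t<q$ by \eqref{dimG}. But $Q$ permutes the kernels transitively, so $t$ is a power of $q$. Hence $t=1$, and \emph{each coordinate projection $G\to K$ is an isomorphism}.

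In these two cases, and trivially when $K$ is finite, $G\cap\ker\pr_1$ is finite. The system $\tilde V_{k+1}$ is an extension of $V_{k+1}\vee\tilde V_k$ by this group, and $V_{k+1}\vee\tilde V_k$ is a tower of dimension zero over $V_{k+1}$ by (i). This proves (i) for $k+1$.

\medskip\noindent\textbf{Step 2: Invariance under $T$.}
By (ii), $T\sigma$ is another $T^p$-ergodic measure lying over the measure of $\tilde V_k$. By (F1), $T\sigma=\sigma a$ for some $a\in K^Q$. The map $T$ commutes with the right translations and with the action of $Q$. This has three consequences:
\begin{itemize}
\item $\sigma a^p=T^p\sigma=\sigma$, so $a^p\in G$;
\item $T\sigma$ has stabilizer $G$, so $a$ normalizes $G$;
\item $T\sigma$ is $Q$-invariant, so $\gamma(a)\in Ga$ for every $\gamma\in Q$.
\end{itemize}
We have to show that $a\in G$.

If $K$ is finite, the order of $a$ is prime to $p$, so $a^p\in G$ gives $a\in G$.

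If $K$ is a circle, then $a^{|Q|}$ is congruent modulo $G$ to $\prod_{\gamma\in Q}\gamma(a)$. This product is diagonal, so it belongs to $G$. Since also $a^p\in G$ and $p\nmid|Q|$, we get $a\in G$.

If $K$ is simple, multiply $a$ by an element of $G$ to arrange $\pr_1(a)=1$. Conjugation by $a$ preserves $G$, on which $\pr_1$ is injective, so $a$ centralizes $G$. Every coordinate of $a$ is then central in $K$, and $a=1$.

Thus $T\sigma=\sigma$, which completes the induction. \qed

\section{From joinings to M\"obius disjointness: proof of Proposition \ref{criterion}}\label{sec-katai}

We first extend Theorem \ref{aop} to the non-ergodic measures that occur.

\begin{Lemma}\label{nonergodic}
Let $\kappa$ be a countable convex combination of measures of Lie type on $(Z,T)$. Let $\psi:Z\to[-1,1]$ be orthogonal in $L^2(\kappa)$ to all $T^l$-invariant functions, for every $l\ge1$. Given $\eps>0$, the following holds for all sufficiently large distinct primes $p,q$. If $\rho$ is a $T^p\times T^q$-invariant probability measure on $Z\times Z$ whose marginals satisfy
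\begin{equation}\label{marginals}
\frac1p\sum_{0\le c<p}T^c\rho_1\le2\kappa,\qquad\frac1q\sum_{0\le c<q}T^c\rho_2\le2\kappa,
\end{equation}
then $|\int\psi\otimes\psi\,d\rho|\le\eps$.
\end{Lemma}

\begin{proof}
The system $(Z,\kappa,T)$ is a factor of a countable disjoint union $\bigsqcup_iX_i\times\Omega_i$, where the $X_i$ are Lie towers. Since $\rho_1,\rho_2\ll\kappa$, we can lift $\rho$ relatively independently to the square of this union, keeping its invariance and \eqref{marginals}. The hypothesis on $\psi$ says that its ergodic averages along each $T^l$ tend to zero, so it also lifts. We may thus assume that $Z$ is this union.

Put $\Omega=\bigsqcup_i\Omega_i$, and write $\psi_\omega\in L^2(X_i)$ for the restriction of $\psi$ to $X_i\times\{\omega\}$. For almost every $\omega$ it is orthogonal to the rational eigenfunctions. By tightness there is a set $\Omega'\subset\Omega$ of measure greater than $1-\eps/8$, meeting only finitely many $\Omega_i$, such that the functions $\psi_\omega$ with $\omega\in\Omega'$ lie in compact subsets of the spaces $L^2(X_i)$.

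Disintegrate $\rho$ over $(\omega,\omega')\in\Omega\times\Omega$. By \eqref{marginals}, the pairs outside $\Omega'\times\Omega'$ have mass at most $\eps/2$. For large $p,q$, the maps $T^p$ and $T^q$ are ergodic on the finitely many towers concerned. As $\rho_1$ is absolutely continuous and $T^p$-invariant, its conditional measure given $\omega\in\Omega'\cap\Omega_i$ is the measure of $X_i$. This ergodic measure is an average of the $T^p$-invariant first marginals of the $\rho_{\omega,\omega'}$, so it equals almost all of them. The same applies to the second marginals. Hence for almost every $(\omega,\omega')\in\Omega'\times\Omega'$, the measure $\rho_{\omega,\omega'}$ is a joining of some $(X_i,T^p)$ and $(X_{i'},T^q)$. The convergence in Theorem \ref{aop} is uniform on compact sets of functions $f$. So $|\int\psi_\omega\otimes\psi_{\omega'}\,d\rho_{\omega,\omega'}|\le\eps/2$ for these pairs once $p$ and $q$ are large.
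\end{proof}

\noindent\textbf{Step 1: Pseudo-orbits.}
Suppose that \eqref{short} fails, for a function $f$ that we may take real. Then there are $\delta>0$ and $M_k,N_k\to\infty$, with $N_k/M_k\to\infty$, for which the average in \eqref{short} exceeds $\delta$. Restrict $n$ to the best residue class modulo $M_k$. On each of the resulting blocks of length $M_k$, choose a point that attains the supremum and a sign that removes the absolute value. To absorb the signs, replace $Z$ by $Z\times\{\pm1\}$, with the identity on the second factor; this preserves the hypothesis.

We obtain sequences $z_n=z_n^{(k)}$, $1\le n\le N_k$, such that $z_{n+1}=Tz_n$ for all but $o(N_k)$ values of $n$, and along which some continuous function correlates with $\mu$. We drop the index $k$. Along a subsequence,
\[
\frac1N\sum_{n\le N}\delta_{z_n}\to\kappa,\qquad\frac1N\sum_{n\le N}\mu(n)\delta_{z_n}\to\psi\kappa
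\]
weakly, where $\kappa$ is invariant and $\psi:Z\to[-1,1]$ is not zero in $L^2(\kappa)$. We derive a contradiction by showing that $\psi=0$.

\medskip\noindent\textbf{Step 2: The rational spectrum.}
For $g\in C(Z)$ and $l,M\ge1$,
\[
\int\psi\cdot\frac1M\sum_{h\le M}g\circ T^{lh}\,d\kappa=\lim_{N}\frac1N\sum_{lM<n\le N}g(z_n)\,\frac1M\sum_{h\le M}\mu(n-lh).
\]
By \eqref{mrt} this tends to zero as $M\to\infty$. By the mean ergodic theorem, $\psi$ is orthogonal to the projection of $g$ on the $T^l$-invariant functions. These projections are dense among such functions, so $\psi$ satisfies the hypothesis of Lemma \ref{nonergodic}.

\medskip\noindent\textbf{Step 3: K\'atai's argument.}
Fix $0<\eps<1$, and let $\mathcal P_i$ be the set of primes in $(2^i,2^{i+1}]$. Choose $a$ so that Lemma \ref{nonergodic} applies to primes above $2^a$ and $|\mathcal P_i|\ge1/\eps$ for $i\ge a$. Choose $b$ so that $\mathcal P=\bigcup_{a\le i<b}\mathcal P_i$ satisfies
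\[
\ell:=\sum_{p\in\mathcal P}\frac1p\ge\frac1\eps .
\]
Finally choose a continuous $g:Z\to[-1,1]$ with $\|g-\psi\|_{L^1(\kappa)}\le2^{-b}\eps$, and put $u(n)=g(z_n)$.

Let $p\ne q$ belong to the same $\mathcal P_i\subset\mathcal P$, and let $N'=N/\max(p,q)$. Every limit point $\rho$ of $\frac1{N'}\sum_{n\le N'}\delta_{(z_{pn},z_{qn})}$ is $T^p\times T^q$-invariant. It satisfies \eqref{marginals}, because $pN'$ and $qN'$ lie in $[N/2,N]$. In particular $\rho_1,\rho_2\le2^{b+1}\kappa$, so Lemma \ref{nonergodic} gives $|\int g\otimes g\,d\rho|\le5\eps$. That is,
\[
\Big|\sum_{n\le N'}u(pn)u(qn)\Big|\le(5\eps+o(1))\frac N{2^i}.
\]
Apply the Cauchy--Schwarz inequality in $n\le N/2^i$, and bound the terms with $p=q$ trivially. This yields
\begin{equation}\label{block}
\Big|\sum_{p\in\mathcal P_i}\sum_{n\le N/p}\mu(n)u(pn)\Big|\le\big(\sqrt{6\eps}+o(1)\big)\frac{N|\mathcal P_i|}{2^i}.
\end{equation}

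Let $\omega_{\mathcal P}(n)$ be the number of primes in $\mathcal P$ dividing $n$. Then $\frac1N\sum_{n\le N}(\omega_{\mathcal P}(n)-\ell)^2\le\ell+o(1)$. Also $\mu(pn)=-\mu(n)$ unless $p\mid n$, and $\sum_pp^{-2}<1$. Therefore
\[
\Big|\frac1N\sum_{n\le N}\mu(n)u(n)+\frac1{\ell N}\sum_{p\in\mathcal P}\sum_{n\le N/p}\mu(n)u(pn)\Big|\le\frac1{\sqrt\ell}+\frac1\ell+o(1).
\]
We have $\sum_{a\le i<b}|\mathcal P_i|2^{-i}\le2\ell$, so \eqref{block} gives $|\int g\psi\,d\kappa|\le7\sqrt\eps$. Hence $\int\psi^2\,d\kappa\le8\sqrt\eps$. Since $\eps$ is arbitrary, $\psi=0$. \qed

\section{Invariant measures of the extensions: proof of Proposition \ref{measures}}\label{sec-measures}

The reductions in this section are classical in substance; see \cite{F61} for circle maps and \cite[Chapter 3]{Z84} for projective actions. We give the arguments because we need them for non-ergodic measures.

\begin{Lemma}\label{compact}
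Let $(Y,\nu,T)$ be a factor of a Lie tower. Let a compact Lie group $K$ act continuously on a compact metric space $F$, and let $\phi:Y\to K$ be measurable. If $\kappa$ is invariant under $(y,\zeta)\mapsto(Ty,\phi(y)\zeta)$ and projects to $\nu$, then $(Y\times F,\kappa)$ is a factor of the product of a Lie tower and an identity map.
\end{Lemma}

\begin{proof}
Lifting $\kappa$ relatively independently, we may assume that $Y$ is a Lie tower. By (F1), after conjugating $\phi$ and shrinking $K$, we may assume that the $K$-extension $X$ of $Y$ defined by $\phi$ is ergodic. It is then a Lie tower. Let $(y,\zeta)$ have law $\kappa$, and let $k$ be independent of it with Haar distribution. The law of $((y,k),k^{-1}\zeta)$ is a joining of the ergodic system $X$ with the identity map of $F$, so it is a product measure. The map $((y,k),\zeta')\mapsto(y,k\zeta')$ is a factor map from it onto $\kappa$.
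\end{proof}

This settles case (c). In the other cases write $\kappa=\int\delta_y\otimes\kappa_y\,d\nu(y)$, so that the fibre map over $y$ sends $\kappa_y$ to $\kappa_{Ty}$. We split $\kappa$ into countably many invariant pieces to which Lemma \ref{compact} applies after normalization.

\subsection{Circle homeomorphisms}
The list of masses of the atoms of $\kappa_y$ is an invariant function of $y$, hence almost surely constant. The $n$ atoms of a given mass form an invariant piece. Numbering them measurably identifies this piece with a skew product with fibre $\{1,\dots,n\}$ and group $S_n$.

Let $\kappa'_y$ be the normalized non-atomic part of $\kappa_y$, if there is one. The map $\theta\mapsto\kappa'_y([0,\theta])\bmod1$ is an isomorphism from $(\T,\kappa'_y)$ to $\T$ with Lebesgue measure. In these coordinates each $g_y$ becomes a rotation or a reflection. So this piece is a skew product with fibre $\T$ and group $O(2)$.

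\subsection{Projective actions}
Say that a nonzero finite measure on $\mathbb P(E)$ is \emph{spread in $E$} if it vanishes on $\mathbb P(E')$ for every proper subspace $E'$ of $E$.

Such a measure $\sigma$ determines a Euclidean structure on $E$ up to scaling, known as Tyler's estimator \cite{T}. To see this, fix a positive definite quadratic form $b_0$ and consider
\[
J(b)=\int\log\frac{b(v)}{b_0(v)}\,d\sigma([v])
\]
on the symmetric space of positive definite forms with the same determinant as $b_0$. In suitable coordinates a geodesic is $b_t(v)=\sum_ie^{ta_i}v_i^2$, where $\sum_ia_i=0$ and $a\ne0$. Almost every $v$ has all its coordinates nonzero. So $J(b_t)$ is strictly convex in $t$ and tends to $+\infty$ as $t\to\pm\infty$. Hence $J$ has a unique minimizer. Changing $b_0$ only rescales the minimizer, so the construction commutes with linear isomorphisms. By uniqueness it is measurable in $\sigma$.

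Every finite measure on $\RP^{m-1}$ is uniquely a countable sum of measures spread in distinct subspaces: remove first the atoms, then the projective lines charged by the remainder, and so on. This decomposition is measurable and commutes with linear maps. Apply it to $\kappa_y$. By ergodicity, the list of dimensions and masses of the summands is almost surely constant. The $n$ summands with a given dimension $j$ and a given mass form an invariant piece of $\kappa$.

The matrix $A(y)$ maps the corresponding subspaces over $y$ to those over $Ty$, and it is conformal on each of them for the Euclidean structures just defined. Number the subspaces and choose orthonormal bases measurably. This identifies the piece with an invariant measure for a skew product whose fibre is the disjoint union of $n$ copies of $\RP^{j-1}$ and whose group is $O(j)^n\rtimes S_n$. Lemma \ref{compact} completes the proof. \qed

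\section{Skew products on $\T^3$: proof of Proposition \ref{barrier}}\label{sec-barrier}

Write $\Delta w(n)=w(n+1)-w(n)$. Suppose that \eqref{fourier} fails, so that the upper limit in $N$ exceeds some $\delta>0$ for arbitrarily large $M$.

We claim that, given $\eps>0$ and $N_0$, there are arbitrarily large $N$ and finitely supported functions $w:\Z\to\R$ such that
\begin{equation}\label{phase}
w(n)=0\ \text{ for }n\le N_0,\qquad|\Delta^2w|\le\eps,\qquad\operatorname{Re}\frac1N\sum_{n\le N}\mu(n)e(w(n))\ge\frac\delta2 .
\end{equation}
Fix an integer $R\ge2/\eps$, and one of the above values of $M$ that is much larger than $R/\delta$. For suitable large $N$, divide $[1,N]$ into blocks of length $M$ with the best offset. On each block choose an affine function with slope in $[0,1]$, so that the resulting function $w_0$ satisfies $\operatorname{Re}\sum_{n\le N}\mu(n)e(w_0(n))\ge\frac34\delta N$. We may take $w_0=0$ up to $N_0+R$. Adding integers on the blocks, we arrange $|\Delta w_0|\le2$, and beyond $N$ we bring $w_0$ back to zero while keeping this bound. Let $w(n)$ be the average of $w_0$ over $[n-R,n+R]$. Then $|\Delta^2w|\le4/(2R+1)\le\eps$, and on $[1,N]$ we have $w=w_0$ except within distance $R$ of the ends of the blocks. This proves the claim.

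We now choose $N_k$, $w_k$ and $u_k\in C^0(\T,\R)$ inductively for $k\ge1$, starting from $N_0=1$. Take $N_k>N_{k-1}$ and $w_k$ as in \eqref{phase}, with $\eps=2^{-k}$ and with $w_k$ vanishing up to $N_{k-1}$. Put
\[
u_k(x)=\sum_nw_k(n)\,b_k(x-n\alpha),
\]
where $b_k:\T\to[0,1]$ is continuous, $b_k(0)=1$, and $b_k$ is supported in a short interval. If this interval is short enough, then
\begin{itemize}
\item $u_k(n\alpha)=w_k(n)$ for $0\le n\le N_k$;
\item $g_k(x):=u_k(x+2\alpha)-2u_k(x+\alpha)+u_k(x)=\sum_n\Delta^2w_k(n)\,b_k(x-n\alpha)$ is bounded by $2^{-k}$;
\item $u_k$ vanishes outside a finite union $D_k$ of intervals of total length at most $2^{-k}\delta/20$.
\end{itemize}
By equidistribution we may also take $N_k$ so large that $n\alpha\in\bigcup_{j<k}D_j$ for at most $\delta N_k/10$ values of $n\le N_k$.

The function $g=\sum_kg_k$ is continuous. For each $n\ge0$ the sum $z_n=\sum_ku_k(n\alpha)$ has finitely many nonzero terms, and $\Delta^2z_n=g(n\alpha)$. So $(n\alpha,\Delta z_n,z_n)$ is, modulo $1$, an orbit of $(x,y,z)\mapsto(x+\alpha,y+g(x),z+y)$. Moreover $z_n=w_k(n)$ for all but $\delta N_k/10$ values of $n\le N_k$. Hence
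\[
\operatorname{Re}\frac1{N_k}\sum_{n\le N_k}\mu(n)e(z_n)\ge\frac\delta2-\frac\delta5
\]
for every $k$, which contradicts \eqref{sarnak}. \qed

\begin{thebibliography}{99}

\bibitem{ADKL} J. Aaronson, A. I. Danilenko, J. Ku\l aga-Przymus and M. Lema\'nczyk, \emph{Unveiling universality, encloseness, and orthogonality in dynamics}, with an appendix by T. Austin, arXiv:2604.21392.

\bibitem{BSZ} J. Bourgain, P. Sarnak and T. Ziegler, \emph{Disjointness of Moebius from horocycle flows}, in: From Fourier analysis and number theory to Radon transforms and geometry, Springer, 2013.

\bibitem{CWZ} Y. Chang, J. Wang and J. Zhou, \emph{Quantitative rigidity of pseudo-rotations on the two-torus and Sarnak's conjecture}, arXiv:2608.26976.

\bibitem{dF} A. de Faveri, \emph{M\"obius disjointness for $C^{1+\eps}$ skew products}, Int. Math. Res. Not. (2022).

\bibitem{AKLR} E. H. El Abdalaoui, J. Ku\l aga-Przymus, M. Lema\'nczyk and T. de la Rue, \emph{M\"obius disjointness for models of an ergodic system and beyond}, Israel J. Math. 228 (2018).

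\bibitem{ALR} E. H. El Abdalaoui, M. Lema\'nczyk and T. de la Rue, \emph{Automorphisms with quasi-discrete spectrum, multiplicative functions and average orthogonality along short intervals}, Int. Math. Res. Not. (2017).

\bibitem{FFKL} L. Flaminio, K. Fr\k aczek, J. Ku\l aga-Przymus and M. Lema\'nczyk, \emph{Approximate orthogonality of powers for ergodic affine unipotent diffeomorphisms on nilmanifolds}, Studia Math. 244 (2019).

\bibitem{FH} N. Frantzikinakis and B. Host, \emph{The logarithmic Sarnak conjecture for ergodic weights}, Ann. of Math. 187 (2018).

\bibitem{F61} H. Furstenberg, \emph{Strict ergodicity and transformation of the torus}, Amer. J. Math. 83 (1961).

\bibitem{F77} H. Furstenberg, \emph{Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions}, J. Analyse Math. 31 (1977).

\bibitem{G} E. Glasner, \emph{Ergodic theory via joinings}, Math. Surveys Monogr. 101, Amer. Math. Soc., 2003.

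\bibitem{HTX} W. Huang, M. Tan and L. Xu, \emph{Almost countable spectrum and logarithmic Sarnak conjecture}, arXiv:2511.04419.

\bibitem{HWWZ} W. Huang, J. Wang, Z. Wang and Q. Zhou, \emph{Quantitative almost reducibility and M\"obius disjointness for analytic quasiperiodic Schr\"odinger cocycles}, arXiv:2111.04251.

\bibitem{HWY} W. Huang, Z. Wang and X. Ye, \emph{Measure complexity and M\"obius disjointness}, Adv. Math. 347 (2019).

\bibitem{KLR} A. Kanigowski, M. Lema\'nczyk and M. Radziwi\l\l, \emph{Rigidity in dynamics and M\"obius disjointness}, Fund. Math. 255 (2021).

\bibitem{K} I. K\'atai, \emph{A remark on a theorem of H. Daboussi}, Acta Math. Hungar. 47 (1986).

\bibitem{KL} J. Ku\l aga-Przymus and M. Lema\'nczyk, \emph{The M\"obius function and continuous extensions of rotations}, Monatsh. Math. 178 (2015).

\bibitem{LS} J. Liu and P. Sarnak, \emph{The M\"obius function and distal flows}, Duke Math. J. 164 (2015).

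\bibitem{MRT} K. Matom\"aki, M. Radziwi\l\l\ and T. Tao, \emph{An averaged form of Chowla's conjecture}, Algebra Number Theory 9 (2015).

\bibitem{O} OpenAI, \emph{Ordinary two-point correlations of multiplicative functions}, preprint, September 2026, github.com/openai/math.

\bibitem{P} C. Pilatte, \emph{Improved bounds for the Fourier uniformity conjecture}, arXiv:2604.26564.

\bibitem{S} P. Sarnak, \emph{Three lectures on the M\"obius function, randomness and dynamics}, lecture notes, Institute for Advanced Study.

\bibitem{T} D. E. Tyler, \emph{A distribution-free $M$-estimator of multivariate scatter}, Ann. Statist. 15 (1987).

\bibitem{W} Z. Wang, \emph{M\"obius disjointness for analytic skew products}, Invent. Math. 209 (2017).

\bibitem{Z76} R. J. Zimmer, \emph{Extensions of ergodic group actions}, Illinois J. Math. 20 (1976).

\bibitem{Z84} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

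\end{thebibliography}

\end{document}
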